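\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\capp}{\operatorname{cap}_p}
\newcommand{\dive}{\operatorname{div}}
\newcommand{\osc}{\operatorname{osc}}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\eps}{\varepsilon}
\newcommand{\vfi}{\varphi}
\newcommand{\psob}{L^{p}(0,T;W^{1,p}_{0}(\Omega))}
\newcommand{\rest}{\mathbin{\llcorner}}
\newcommand{\step}[1]{\medskip\noindent{\it #1}}

\begin{document}

\title[Uniqueness for parabolic equations with general measure data]
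{Existence and uniqueness of renormalized solutions to singular parabolic equations with general measure data}
\author{Claude}
\date{Autonomous unpublished manuscript}

\keywords{Nonlinear parabolic equations, measure data, renormalized solutions, uniqueness, parabolic capacity}
\subjclass[2020]{35K92, 35K67, 35R06, 35A02}

\begin{abstract}
We study parabolic problems modelled on
$$
\begin{cases}
u_t-\Delta_p u=\mu & \text{in } (0,T)\times\Omega,\\
u=u_0 & \text{on } \{0\}\times\Omega,\\
u=0 & \text{on } (0,T)\times\partial\Omega,
\end{cases}
$$
where the bounded measure $\mu$ may change sign and may charge sets of zero capacity. For $\frac{2N}{N+1}<p\le 2$ we prove that there is exactly one renormalized solution, and that comparison and $L^1$ contraction hold. Uniqueness for the stationary problem follows in the same range. Existence holds for every $p>\frac{2N}{N+1}$ and fails for the remaining exponents. Uniqueness can fail if the operator is only strictly monotone.
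\end{abstract}

\maketitle

\section{Introduction}

Given a bounded open set $\Omega\subset\R^N$, $N\ge2$, and numbers $T>0$, $p>1$, we are concerned with problems of the type
\begin{equation}\label{model}
\begin{cases}
u_t-\Delta_p u=\mu & \text{in } Q=(0,T)\times\Omega,\\
u=u_0 & \text{on } \{0\}\times\Omega,\\
u=0 & \text{on } (0,T)\times\partial\Omega.
\end{cases}
\end{equation}
Here $\Delta_pu=\dive(|\nabla u|^{p-2}\nabla u)$, $u_0\in L^1(\Omega)$, and $\mu$ is a bounded Radon measure on $Q$.

Renormalized solutions of \eqref{model} exist and are unique if $\mu\in L^1(Q)$ (see \cite{BlMu}) and, more generally, if $\mu$ is \emph{diffuse}, that is, if it vanishes on sets of zero parabolic $p$-capacity (see \cite{DPP,PPP}). For general measures and $p>2-\frac1{N+1}$, existence was obtained in \cite{Pe} and stability in \cite{BVN}, with a formulation that depends on a decomposition of the diffuse part of $\mu$. Petitta and Porretta \cite{PP} gave a formulation which only involves the equations solved by the truncations of $u$. Their main theorem is the existence of such a solution for nonnegative data. The version of their definition for signed measures is used in \cite{PS}.

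Uniqueness for measures with a singular part is known for linear operators, by duality (see \cite{Pe}). For nonlinear operators it is recorded as an open problem in \cite{BVN} and \cite{PS}. The corresponding stationary question goes back to \cite{DMOP}. The partial answers we are aware of require an a priori condition on the difference of the two solutions (\cite{DMOP,Gu}), or concern $p=N$ (\cite{GIS,DHM}), or a Dirac mass (\cite{KV}, and \cite{KaV} for the evolution equation).

Our purpose is to solve the uniqueness problem in the range
$$
\frac{2N}{N+1}<p\le2 .
$$
We show that \eqref{model} has exactly one renormalized solution for every signed measure $\mu$ and every $u_0\in L^1(\Omega)$. No regularity is asked of $\Omega$, and $\Delta_p$ can be replaced by an operator with the same structure and measurable coefficients. Uniqueness for the elliptic problem of \cite{DMOP} follows for the same exponents. The lower bound on $p$ is optimal, since for $p\le\frac{2N}{N+1}$ there is no solution when $\mu$ is a Dirac mass. In particular, this restriction has to be added to \cite[Theorem 1]{PP}. For $p>2$ we prove existence, but we leave uniqueness open.

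Let us describe the idea. If $w=u-v$ is the difference of two solutions and $\tau$ is the difference of their fluxes, then uniqueness amounts to Kato's inequality
$$
\pi:=(w^+)_t-\dive(\chi_{\{w>0\}}\tau)\le0 .
$$
The positive part of $\pi$ lives on the singular set of $\mu$, and $w^-$ produces the same measure $\pi$ as $w^+$. We deduce that, around a typical point of $\pi^+$, the function $w$ changes sign in space at each small scale at which $\mu$ is felt by the equation. Every change of sign costs energy. If the intrinsic heights attached to these scales stay bounded, the total cost is too large. If they are unbounded, a single change of sign is already excluded, because the energy of $w$ in $\{|w|<\ell\}$ is essentially quadratic in $\ell$ where the solutions are large.

Several tools come from earlier work. The existence proof follows the method of equidiffuse approximations of \cite{PPP,PP}. Intrinsic cylinders and the H\"older estimate are taken from \cite{DiB}. Our choice of the heights is in the spirit of \cite{KM}, with their sum in the role of the Wolff potential. Coverings by intrinsic cylinders originate in \cite{KL}; see \cite{Sc} for cylinders of varying shape.

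Section \ref{prel} collects the facts on capacity and the calculus rules that we need. In Section \ref{main} we give the assumptions, the definition of solution and the main result, which is proved in Section \ref{proof}. Section \ref{further} deals with the stationary problem and with the two counterexamples.

\section{Preliminaries on capacity and measures}\label{prel}

\subsection{Parabolic $p$-capacity and diffuse measures}
Let $V=W^{1,p}_0(\Omega)\cap L^2(\Omega)$, and let $W$ be the space of all $y\in L^p(0,T;V)$ with $y_t\in L^{p'}(0,T;V')$, with its natural norm. The capacity $\capp(U)$ of an open set $U\subset Q$ is the infimum of $\|y\|_W$ over all $y\ge\chi_U$. For other sets it is defined by outer approximation (see \cite{DPP}).

We write $\cM(Q)$ for the bounded Radon measures on the open set $Q$. Each $\mu\in\cM(Q)$ splits uniquely as $\mu=\mu_d+\mu_s$, where $\mu_d$ is diffuse and $\mu_s$ is concentrated on a set of zero capacity. Convergence of measures is called \emph{tight} if it holds against all functions in $C(\overline Q)$. We denote by $\rho_n$ a sequence of standard mollifiers in $\R^{N+1}$. The next two facts are proved in \cite[Section 3]{PPP}.

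\begin{proposition}\label{ppp}
Let $m\in\cM(Q)$.

{\rm(i)} If $m=f+g_t+\dive F$ with $f\in L^1(Q)$, $F\in L^{p'}(Q)^N$ and $g\in\psob\cap L^\infty(Q)$, then $m$ is diffuse.

{\rm(ii)} If $m$ is diffuse, then $(\rho_n*m)$ is equidiffuse: $\sup_n\int_A|\rho_n*m|\to0$ as $\capp(A)\to0$.
\end{proposition}

From (i) we obtain a criterion of Frostman type.

\begin{lemma}\label{frost}
Let $1<p\le2$, $0<\eps_0<1$, $\kappa=p+\eps_0(2-p)$, and set $R_r(t,x)=(t-r^\kappa,t+r^\kappa)\times B_r(x)$. If $m\ge0$ has compact support in $Q$ and $m(R_r(z))\le Cr^{N+\eps_0}$ for all $z\in\R^{N+1}$ and $r>0$, then $m$ is diffuse.
\end{lemma}

\begin{proof}
Take $\phi\in C_c^\infty(R_1(0))$ with integral one, and let $\phi_r=r^{-N-\kappa}\phi(t/r^\kappa,x/r)$. Since $-r\partial_r\phi_r=\dive(x\phi_r)+\kappa(t\phi_r)_t$, for small $\bar r$ we have
$$
m=m*\phi_{\bar r}+\int_0^{\bar r}\big(\dive F_r+(g_r)_t\big)\frac{dr}r,\qquad F_r=m*(x\phi_r),\quad g_r=\kappa\, m*(t\phi_r),
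$$
and all these functions are supported in a fixed compact subset of $Q$. The assumption gives
\begin{gather*}
\|F_r\|_\infty\le Cr^{(\eps_0-1)(p-1)},\qquad \|F_r\|_1\le Cr,\\
\|g_r\|_\infty+r\|\nabla g_r\|_\infty\le Cr^{\eps_0},\qquad \|\nabla g_r\|_1\le Cr^{\kappa-1}.
\end{gather*}
Hence $\|F_r\|_{p'}^{p'}+\|\nabla g_r\|_p^p+\|g_r\|_\infty\le Cr^{\eps_0}$. The integrals in $r$ converge in these norms, and Proposition \ref{ppp}(i) applies.
\end{proof}

\subsection{Generalized gradient and chain rule}
Let $T_k(s)=\max(-k,\min(s,k))$. If all truncations of $y$ have a weak spatial gradient, $\nabla y$ is defined by $\nabla y=\nabla T_k(y)$ on $\{|y|<k\}$, as in \cite{B6}. We recall a classical estimate (see \cite{BDGO,BVN}).

\begin{lemma}\label{marc}
Let $I$ be a bounded interval and $B$ a ball. Assume that $T_k(y)\in L^p(I;W^{1,p}(B))$ for all $k$, that $E\ge|\nabla y|^p$, and that
$$
\|y\|_{L^\infty(I;L^1(B))}\le A,\qquad \int_{\{|y|<k\}}E\le Ak\quad\text{for all }k\ge1 .
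$$
Then $\int|y|^q+\int E^{q_1/p}\le C$ whenever $0<q<p-1+\frac pN$ and $0<q_1<p-\frac N{N+1}$, where $C$ depends on $y$ and $E$ only through $A$. The same holds on $I\times\Omega$ if $T_k(y)\in L^p(I;W^{1,p}_0(\Omega))$.
\end{lemma}

\begin{proof}
The Gagliardo--Nirenberg inequality gives $\int|T_k(y)|^{p(N+1)/N}\le Ck$, so $|\{|y|\ge k\}|\le Ck^{1-p(N+1)/N}$. Then use $|\{E>\Lambda\}|\le Ak/\Lambda+|\{|y|\ge k\}|$ with $k^{p(N+1)/N}=\Lambda$.
\end{proof}

\begin{lemma}\label{chain}
For $i=1,2$ let $y_i\in\psob\cap L^\infty(Q)$, $F_i\in L^{p'}(Q)^N$ and $m_i\in\cM(Q)$ satisfy $(y_i)_t-\dive F_i=m_i$ in $\cD'(Q)$. Put $y=(y_1,y_2)$.

{\rm(i)} For $\Psi\in C^2(\R^2)$ with bounded gradient, the distribution
$$
\cL\Psi=\Psi(y)_t-\dive\Big(\sum_i\partial_i\Psi(y)F_i\Big)+\sum_iF_i\cdot\nabla\big(\partial_i\Psi(y)\big)
$$
is a measure, and $|\cL\Psi|\le\sum_i\|\partial_i\Psi\|_\infty|m_i|$.

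{\rm(ii)} Let $\Phi\in C^2(\R)$ with $\Phi'(0)=0$ and $|\Phi'|\le1$. If $0\le\psi\in C^\infty(\R^{N+1})$ vanishes for $t$ near $0$ and near $T$, then
$$
-\int_Q\Phi(y_1)\psi_t+\int_QF_1\cdot\nabla\big(\Phi'(y_1)\psi\big)\le\int_Q\psi\,d|m_1| .
$$
\end{lemma}

\begin{proof}
(i) If $y$ and $F_i$ are replaced by their convolutions with $\rho_n$, the expression equals $\sum_i\partial_i\Psi(\rho_n*y)\,\rho_n*m_i$ locally in $Q$. Let $n\to\infty$.

(ii) Mollify in time only, and call $y^n,F^n,m^n$ the regularizations of $y_1,F_1,m_1$. For fixed $t$, the function $\Phi'(y^n(t))$ is the limit in $W^{1,p}_0(\Omega)$ of test functions bounded by one. Therefore
$$
\int_\Omega\Phi(y^n)_t\,\psi+\int_\Omega F^n\cdot\nabla\big(\Phi'(y^n)\psi\big)\le\int_\Omega\psi\,d|m^n(t)| .
$$
Integrate in $t$ and let $n\to\infty$.
\end{proof}

We finally fix some auxiliary functions. Let $H(s)=\int_0^s(1-|r|/2)^+dr$, so that $\frac12\chi_{[-1,1]}\le H'\le\chi_{[-2,2]}$ and $0\le1-|H|\le H'$. For $0<h\le\ell$ set
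$$
\Theta_h(s)=\int_0^sH(r/h)\,dr,\qquad \Phi_{h,\ell}=\Theta_h-\Theta_\ell .
$$
These are even functions of class $C^2$. The function $\Theta_h$ is convex and $1$-Lipschitz, while $\Phi_{h,\ell}$ is constant for $|s|\ge2\ell$ and satisfies
\begin{equation}\label{Phi}
0\le\Phi_{h,\ell}\le2\ell,\quad |\Phi_{h,\ell}'(s)|\le H'(s/\ell),\quad
\Phi_{h,\ell}''(s)=\frac{H'(s/h)}h-\frac{H'(s/\ell)}\ell .
\end{equation}
By $\omega(k)$ we denote a quantity which tends to zero as $k\to\infty$.

\section{Assumptions, renormalized formulation and main result}\label{main}

Let $a:Q\times\R^N\to\R^N$ be a Carath\'eodory function. We always assume that, for a.e.\ $(t,x)$ and all $\xi\ne\eta$,
\begin{gather}
a(t,x,\xi)\cdot\xi\ge\alpha|\xi|^p,\label{a1}\\
|a(t,x,\xi)|\le\beta\big[b(t,x)+|\xi|^{p-1}\big],\label{a2}\\
[a(t,x,\xi)-a(t,x,\eta)]\cdot(\xi-\eta)>0,\label{a3}
\end{gather}
with $\alpha,\beta>0$ and $0\le b\in L^{p'}(Q)$. These are the hypotheses of \cite{PP}, and they imply $a(t,x,0)=0$. For uniqueness we also ask that
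\begin{gather}
[a(t,x,\xi)-a(t,x,\eta)]\cdot(\xi-\eta)\ge\alpha(|\xi|+|\eta|)^{p-2}|\xi-\eta|^2,\label{a4}\\
|a(t,x,\xi)-a(t,x,\eta)|\le\beta(|\xi|+|\eta|)^{p-2}|\xi-\eta| .\label{a5}
\end{gather}
The $p$-Laplacian satisfies all five conditions. For $\mu\in\cM(Q)$ and $u_0\in L^1(\Omega)$, both of arbitrary sign, we consider
\begin{equation}\label{pb}
\begin{cases}
u_t-\dive a(t,x,\nabla u)=\mu & \text{in } Q,\\
u(0,\cdot)=u_0 & \text{in } \Omega,\\
u=0 & \text{on } (0,T)\times\partial\Omega.
\end{cases}
\end{equation}

\begin{definition}\label{def}
We call $u\in L^1(Q)$ a renormalized solution of \eqref{pb} if, for each $k>0$, $T_k(u)\in\psob$ and there is $\nu^k\in\cM(Q)$ with
\begin{multline}\label{req}
-\int_QT_k(u)\vfi_t+\int_Qa(t,x,\nabla T_k(u))\cdot\nabla\vfi\\
=\int_Q\vfi\,d\mu_d+\int_Q\vfi\,d\nu^k+\int_\Omega T_k(u_0)\vfi(0)
\end{multline}
for all $\vfi\in C_c^\infty([0,T)\times\Omega)$, and if
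\begin{equation}\label{lim}
(\nu^k)^\pm\to\mu_s^\pm\quad\text{tightly as }k\to\infty .
\end{equation}
\end{definition}

\begin{remark}\label{rem}
The measures $\nu^k$ are diffuse, by Proposition \ref{ppp}(i). Condition \eqref{lim} is equivalent to
\begin{equation}\label{crit}
\nu^k\to\mu_s\ \text{ in }\cD'(Q),\qquad \limsup_{k\to\infty}|\nu^k|(Q)\le|\mu_s|(Q).
\end{equation}
Indeed, under \eqref{crit}, weak limits of $(\nu^k)^+$ and $(\nu^k)^-$ on $\overline Q$ along a subsequence differ by $\mu_s$ in $Q$. So they dominate $\mu_s^+$ and $\mu_s^-$, and the bound on the mass forces equality.

In \cite{PP} the data and the measures $\nu^k$ are nonnegative. We impose no sign on $\nu^k$ even if $\mu\ge0$, because $\nu^k=-\mu_d$ on any open set where $u>k$. Solutions in the sense of \cite{PP}, \cite{PS} or \cite{PPP} satisfy Definition \ref{def}, so our uniqueness result applies to all of them.
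\end{remark}

\begin{proposition}\label{basic}
Assume \eqref{a1}--\eqref{a3}. Let $u$ be a renormalized solution of \eqref{pb} and let $\sigma=a(t,x,\nabla u)$.

{\rm(i)} For every interval $I\Subset(0,T)$ we have $u\in L^\infty(I;L^1(\Omega))$ and
\begin{equation}\label{enu}
\int_{I\times\Omega}|\nabla T_k(u)|^p\le C_Ik\qquad\text{for all }k>0 .
\end{equation}
Moreover $\sigma\in L^1_\loc(Q)^N$ and $u_t-\dive\sigma=\mu$ in $\cD'(Q)$.

{\rm(ii)} For $S\in C^2(\R)$ put $\cL S=S(u)_t-\dive(S'(u)\sigma)+S''(u)\sigma\cdot\nabla u$. Then
\begin{align}
\cL S&\le\|S'\|_\infty|\mu| &&\text{if $S$ is convex and Lipschitz},\label{convu}\\
|\cL S|&\le\|S'\|_\infty|\mu_d| &&\text{if $S'$ has compact support}.\label{renu}
\end{align}

{\rm(iii)} Let $v$ be a second renormalized solution of \eqref{pb}, and set
\begin{equation}\label{wte}
w=u-v,\quad \nabla w=\nabla u-\nabla v,\quad \tau=\sigma-a(t,x,\nabla v),\quad e=\tau\cdot\nabla w\ge0 .
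\end{equation}
For every convex Lipschitz $\Phi\in C^2(\R)$,
\begin{equation}\label{convw}
\Phi(w)_t-\dive(\Phi'(w)\tau)+\Phi''(w)e\le2\|\Phi'\|_\infty|\mu_s| .
\end{equation}
In particular, for $D\Subset Q$ and all $\ell>0$,
\begin{equation}\label{enw}
\int_{D\cap\{|w|<\ell\}}e\le C_D\,\ell .
\end{equation}
\end{proposition}

\begin{proof}
(i) Apply Lemma \ref{chain}(ii) to $T_n(u)$, with $\Phi=\Theta_k$ and $\psi=\psi(t)\in[0,1]$. As $n\to\infty$ we get
$$
-\int_Q\Theta_k(u)\psi'+\frac\alpha{2k}\int_Q|\nabla T_k(u)|^p\psi\le|\mu|(Q).
$$
Since $|s|-2k\le\Theta_k(s)\le|s|$, a function $\psi$ equal to one on $I$ gives \eqref{enu}, and approximations of $\psi\chi_{(0,t)}$ give the bound in $L^\infty(I;L^1(\Omega))$. By Lemma \ref{marc}, $\sigma$ is locally integrable, so we can let $k\to\infty$ in \eqref{req}.

(ii) By Lemma \ref{chain}(i), the expression $\cL S$ formed with $T_n(u)$ is bounded in absolute value by $\|S'\|_\infty(|\mu_d|+|\nu^n|)$, which converges to $\|S'\|_\infty|\mu|$. For convex $S$, Fatou's lemma gives \eqref{convu}, including the local integrability of the last term of $\cL S$. If $S'$ has compact support, the expression does not depend on $n$ for $n$ large, so $|\cL S|\le\|S'\|_\infty|\mu|$. But $\cL S$ is diffuse by Proposition \ref{ppp}(i), and \eqref{renu} follows.

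(iii) Let $w_n=T_n(u)-T_n(v)$ and $\tau_n=a(t,x,\nabla T_n(u))-a(t,x,\nabla T_n(v))$. If $\tilde\nu^n$ are the measures associated with $v$, then
\begin{equation}\label{wn}
(w_n)_t-\dive\tau_n=\nu^n-\tilde\nu^n,\qquad \tau_n\cdot\nabla w_n\ge0 .
\end{equation}
Lemma \ref{chain}(i) and Fatou's lemma give \eqref{convw}. The choice $\Phi=\Theta_\ell$ gives \eqref{enw}.
\end{proof}

Our main result is the following.

\begin{theorem}\label{thm}
Let $p>\frac{2N}{N+1}$, $\mu\in\cM(Q)$ and $u_0\in L^1(\Omega)$, and assume \eqref{a1}--\eqref{a3}.

{\rm(a)} Problem \eqref{pb} has a renormalized solution.

{\rm(b)} If $p\le2$ and \eqref{a4}--\eqref{a5} hold, the renormalized solution is unique. Moreover, let $u,\bar u$ be the solutions with data $(\mu,u_0)$, $(\bar\mu,\bar u_0)$, and let
$$
d=(\mu-\bar\mu)^+(Q)+\|(u_0-\bar u_0)^+\|_{L^1(\Omega)} .
$$
Then $\|(u-\bar u)^+\|_{L^\infty(0,T;L^1(\Omega))}\le d$ and, for all $k>0$,
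\begin{equation}\label{contr}
\int_{\{0<u-\bar u<k\}}[a(t,x,\nabla u)-a(t,x,\nabla\bar u)]\cdot(\nabla u-\nabla\bar u)\le kd .
\end{equation}
\end{theorem}

\section{Proof of Theorem \ref{thm}}\label{proof}

\subsection{Existence}

\begin{proof}[Proof of Theorem \ref{thm}(a)]
Put $\mu_d^n=\rho_n*\mu_d$, $\mu_s^n=\rho_n*\mu_s$ and $\mu^n=\mu_d^n+\mu_s^n$. Let $u_n\in W$ be the weak solution with data $\mu^n$ and $T_n(u_0)$ (see \cite{Li}), and let $\sigma_n=a(t,x,\nabla u_n)$.

We use two known facts. First, $u_n$ is bounded in $L^\infty(0,T;L^1(\Omega))$, $\int_Q|\nabla T_k(u_n)|^p\le Ck$, and along a subsequence $u_n\to u$ and $\nabla u_n\to\nabla u$ a.e., with $T_k(u)\in\psob$ (see \cite{BoMu,BDGO,PPP}). Second,
\begin{equation}\label{capest}
\capp(\{|u_n|>k\})\le C\max\{k^{-1/p},k^{-1/p'}\}\qquad\text{for }k\ge1,
\end{equation}
with $C$ independent of $n$; this is proved for signed data in \cite[Section 2]{PPP}. Since $p-1+\frac pN>1$, Lemma \ref{marc} shows that $u_n\to u$ and $\sigma_n\to a(t,x,\nabla u)$ in $L^1(Q)$. Thus $u$ solves the equation in $\cD'(Q)$, and
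$$
\nu^k:=T_k(u)_t-\dive a(t,x,\nabla T_k(u))-\mu_d\longrightarrow\mu_s\quad\text{in }\cD'(Q).
$$

Let $S\in C^2(\R)$ be odd and concave on $[0,\infty)$, with $S'=1$ on $[0,k]$ and $S'=0$ on $[k+\delta,\infty)$. The test function $(1-S'(u_n))\operatorname{sign}u_n$ gives
$$
\int_Q|S''(u_n)|\sigma_n\cdot\nabla u_n\le\int_Q(1-S'(u_n))(|\mu_d^n|+|\mu_s^n|)+\int_\Omega(|u_0|-k)^+ .
$$
On the other hand,
$$
S(u_n)_t-\dive(S'(u_n)\sigma_n)-\mu_d^n=S'(u_n)\mu_s^n-(1-S'(u_n))\mu_d^n-S''(u_n)\sigma_n\cdot\nabla u_n .
$$
Hence the $L^1$ norm of the right-hand side is at most
$$
|\mu_s|(Q)+2\sup_n\int_{\{|u_n|>k\}}|\mu_d^n|+\int_\Omega(|u_0|-k)^+=|\mu_s|(Q)+\omega(k),
$$
by \eqref{capest} and Proposition \ref{ppp}(ii). Letting $\delta\to0$ and then $n\to\infty$, we find that $\nu^k\in\cM(Q)$ and that \eqref{crit} holds.

It remains to check the initial condition. Let $y_i\in C([0,T];L^2(\Omega))$ be the solution with zero right-hand side and initial datum $T_i(u_0)$. The $L^1$ contraction for weak solutions gives, in the limit as $n\to\infty$,
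$$
\|u(t)-y_i(t)\|_{L^1(\Omega)}\le\|u_0-T_i(u_0)\|_{L^1(\Omega)}+|\mu|((0,t]\times\Omega)\quad\text{for a.e. }t .
$$
So $u_0$ is the essential limit of $u(t)$ in $L^1(\Omega)$ as $t\to0$, and \eqref{req} follows by a cut-off in time.
\end{proof}

\subsection{A quadratic estimate for the difference of two solutions}
In the rest of this section $\frac{2N}{N+1}<p\le2$ and \eqref{a1}--\eqref{a5} hold. We set $\lambda=p-N(2-p)>0$ and fix exponents
$$
1<q<p-1+\frac pN,\qquad \max\{p-1,2-p\}<q_1<p-\frac N{N+1}.
$$
The second choice is possible because $2p>\frac{4N}{N+1}\ge2+\frac N{N+1}$. Note that $q<2$.

Let $u,v$ be two renormalized solutions of \eqref{pb}. We keep the notation \eqref{wte} and put $G=|\nabla u|+|\nabla v|$. The assumptions give $\sigma\cdot\nabla u\ge c_0(|\nabla u|^p+|\sigma|^{p'})$ for some $c_0=c_0(\alpha,\beta,p)>0$, and
\begin{equation}\label{pt}
|\nabla w|^2\le Ce\,G^{2-p},\qquad |\tau|^{p'}\le Ce,\qquad |\tau||\nabla u|+|\sigma||\nabla w|\le Ce^{1/2}G^{p/2}.
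\end{equation}
For the second inequality use $|\tau|\le\beta|\nabla w|^{p-1}$ and $|\tau||\nabla w|\le Ce$.

By Lemma \ref{marc}, $G^{2-p}\in L^1_\loc(Q)$. The functions $w_n$ in \eqref{wn} satisfy \eqref{enw} and the first inequality in \eqref{pt}, with $\tau_n\cdot\nabla w_n$ in place of $e$, uniformly for large $n$. So $\nabla T_\ell(w_n)$ is locally equi-integrable. It follows that $T_\ell(w)$ has the locally integrable weak gradient $\chi_{\{|w|<\ell\}}\nabla w$.

The next lemma improves \eqref{enw} in the region where the solutions are large.

\begin{lemma}\label{quad}
Let $D\Subset Q$. For $k\ge1$ and $0<\ell\le k$,
$$
\int_{D\cap\{|w|<\ell\}\cap\{\max(|u|,|v|)>k\}}e\le\ell\,\omega(k)+C\frac{\ell^2}k,
$$
where $C$ and $\omega(k)$ do not depend on $\ell$.
\end{lemma}

\begin{proof}
By symmetry it suffices to consider the set $\{|u|>k\}$. Take $\psi\in C_c^\infty(Q)$ with $0\le\psi\le1$ and $\psi=1$ on $D$. Let $\eta:\R\to[0,1]$ be smooth and even, supported in $\{\frac14\le|s|\le2\}$ and equal to one on $[\frac12,1]$. For $i\ge0$ and $0<h\le\ell\le2^i$ define
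$$
f_i(s)=\eta(2^{-i}s)^2,\qquad \Psi_{i,h,\ell}(s_1,s_2)=\Phi_{h,\ell}(s_1-s_2)f_i(s_1).
$$
We apply Lemma \ref{chain}(i) to $y=(T_n(u),T_n(v))$. For $n>2^{i+2}$ the result does not depend on $n$. Writing $\Phi$ for $\Phi_{h,\ell}(w)$ and $f$ for $f_i(u)$, and likewise for their derivatives, it reads
\begin{multline}\label{LPsi}
\cL\Psi_{i,h,\ell}=(\Phi f)_t-\dive(\Phi'f\tau+\Phi f'\sigma)\\
+\Phi''fe+\Phi'f'(\tau\cdot\nabla u+\sigma\cdot\nabla w)+\Phi f''\sigma\cdot\nabla u .
\end{multline}

We claim that the following three sequences are summable:
\begin{gather*}
d_i=\sup_{h\le\ell\le2^i}|\langle\cL\Psi_{i,h,\ell},\psi\rangle|,\qquad
d_i'=\int_{\operatorname{supp}\psi\cap\{2^{i-2}\le|u|\le2^{i+1}\}}(|u|+|\sigma|+|\tau|),\\
d_i''=\liminf_{h\to0}\frac1h\int_QH'(w/h)f_i(u)\,e\,\psi .
\end{gather*}
For $d_i'$ this is clear, and for $d_i''$ it follows from \eqref{enw} and Fatou's lemma. As for $d_i$, the gradient of $\Psi_{i,h,\ell}$ is bounded by a fixed constant and vanishes unless $2^{i-2}\le|s_1|\le2^{i+1}$. So all finite sums $\sum_i\pm\Psi_{i,h_i,\ell_i}$ have uniformly bounded gradients. Since $\cL$ is linear, Lemma \ref{chain}(i) and \eqref{lim} give $\sum_id_i\le C|\mu|(Q)$.

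Now test \eqref{LPsi} with $\psi$. The first two terms on the right contribute at most $Cd_i'$ in absolute value. By \eqref{Phi}, \eqref{pt} and $|f'|\le C2^{-i}f^{1/2}$, the last two terms are bounded in absolute value by
$$
\frac1{2\ell}H'(w/\ell)fe+C\ell\,4^{-i}G^p\chi_{\{|u|,|v|\le2^{i+2}\}} .
$$
We insert the formula for $\Phi''$, use \eqref{enu} for $u$ and $v$, and let $h\to0$. This yields
$$
\frac1{2\ell}\int_QH'(w/\ell)f_i(u)\,e\,\psi\le d_i+Cd_i'+d_i''+C\ell\,2^{-i}.
$$
Summing over all $i$ with $2^i\ge k$ proves the lemma.
\end{proof}

\subsection{Compactness and decay of the oscillation}
Let $P_r=(-r,r)\times B_r(0)$ and
$$
\osc(y;A)=\min_{c\in\R}\Big(\frac1{|A|}\int_A|y-c|^q\Big)^{1/q}.
$$
Consider a function $y\in L^q(P_1)$ with $\nabla T_k(y)\in L^p_\loc(P_1)^N$ for all $k$, a field $F\in L^1_\loc(P_1)^N$ and a measure $m\ge0$, and put $E=|\nabla y|^p+|F|^{p'}$. We call $(y,F,m)$ \emph{admissible} if $\osc(y;P_1)\le1$, $m(P_1)\le1$, and
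\begin{equation}\label{adm}
S(y)_t-\dive(S'(y)F)+c_0S''(y)E\le\|S'\|_\infty m\quad\text{in }\cD'(P_1)
\end{equation}
for every convex Lipschitz $S\in C^2(\R)$. Adding a constant to $y$ preserves admissibility. We say that $y$ is \emph{normalized} if $\int_{P_1}|y|^q\le|P_1|$.

We shall use the local boundedness and H\"older continuity theorems of \cite[Chapters IV and V]{DiB}, classical for $p=2$, in the following form. Let $\frac{2N}{N+2}<p\le2$, and let $y$ be a local weak solution in $P_{3/4}$ of $y_t=\dive A(t,x,\nabla y)$, where $A\cdot\xi\ge c|\xi|^p$ and $|A|\le C|\xi|^{p-1}$. Then $y$ is H\"older continuous in $P_{1/2}$, with exponent and norm controlled by $N,p,c,C$ and a bound on $\|y\|_{L^2(P_{3/4})}$.

\begin{lemma}\label{decay}
{\rm(i)} For $r<1$, admissible triples satisfy $\int_{P_r}E^{q_1/p}\le C_r$. The normalized functions $y$ that occur in them form a relatively compact subset of $L^q_\loc(P_1)$.

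{\rm(ii)} There are $\delta_0\in(0,1)$ and a negative integer power $\theta$ of $2$, with $\max\{\theta,\theta^\lambda\}\le\frac14$, such that every admissible triple with $m(P_1)\le\delta_0$ satisfies
$$
\osc\big(y;(-s,s)\times B_\theta(0)\big)\le\tfrac12\qquad\text{for }s=2^{p-2}\theta^p\text{ and for }s=\theta^\lambda .
$$
\end{lemma}

\begin{proof}
We may assume that $y$ is normalized. All bounds below are local in $P_1$ and independent of the triple. If $S\ge0$, $S''>0$ and $0\le\phi\le1$ is a cut-off function, \eqref{adm} and Young's inequality give
\begin{multline}\label{cacc}
\operatorname*{ess\,sup}_t\int S(y)\phi^p\,dx+\int S''(y)E\phi^p\\
\le C_\phi\int_{\operatorname{supp}\phi}\Big(S(y)+|S'(y)|^pS''(y)^{1-p}\Big)+C\|S'\|_\infty m(P_1).
\end{multline}

(i) Choose $S(0)=S'(0)=0$ and $S''(s)=(1+|s|)^{-q}$. Then $y$ is bounded in $L^\infty_tL^1_x$ and $E(1+|y|)^{-q}$ is bounded in $L^1$. As $|F|\le E(1+|y|)^{-q}+(1+|y|)^{q(p-1)}$, the field $F$ is bounded in $L^1$. Now \eqref{adm} with $S=\Theta_k$ gives $\int_{P_r\cap\{|y|<k\}}E\le C_rk$. By Lemma \ref{marc} we get the bound on $E$, and a bound on $y$ in a Lebesgue space with exponent larger than $q$.

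For fixed $S$ as in \eqref{adm}, the distribution $S(y)_t-\dive(S'(y)F)$ is bounded in $\cD'(P_1)$ and is at most $Cm$. Hence it is locally bounded as a measure. The same is then true if $S$ is a smooth truncation, which is a difference of two such functions. In that case the mollification of $S(y)$ in $x$ at scale $\eps$ is bounded in $BV_\loc(P_1)$, and its distance from $S(y)$ in $L^p_\loc$ is $O(\eps)$. So the functions $S(y)$ are relatively compact in $L^1_\loc$. Together with the higher integrability of $y$, this proves (i).

(ii) Consider admissible triples $(y_n,F_n,m_n)$, with $y_n$ normalized and $m_n(P_1)\to0$. Along a subsequence, $y_n\to y$ a.e.\ and in $L^q_\loc$, and $\nabla T_k(y_n)\rightharpoonup\nabla T_k(y)$ in $L^p_\loc$. Since $q_1>p-1$, we may also assume $F_n\rightharpoonup F$ in $L^1_\loc$. By weak lower semicontinuity, $(y,F,0)$ satisfies \eqref{adm} when $S''$ has compact support. The general case follows by monotone convergence, so $(y,F,0)$ is admissible.

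Suppose that $y$ is bounded in $L^r_\loc$ for some $r\in[q,2]$. Use \eqref{cacc} with $m=0$, $S(0)=S'(0)=0$ and
$$
S''(s)=(1+|s|)^{-q}\min\{1+|s|,k\}^{r+q-2}.
$$
Here $|S'(s)|\le C\min\{1+|s|,k\}^{r-1}$, so $S+|S'|^p(S'')^{1-p}\le C(1+|s|)^r$ uniformly in $k\ge1$. As $k\to\infty$ we obtain bounds for $y$ in $L^\infty_tL^r_x$ and for $(1+|y|)^{r-2}E$ in $L^1$. The parabolic Sobolev inequality, applied to $(1+|y|)^{(r+p-2)/p}$, then bounds $y$ in $L^{\tilde r}_\loc$ with
$$
\tilde r=r+p-2+\frac{rp}N\ge r+\frac\lambda N .
$$
After finitely many steps we may take $r=2$. Thus $y$ is locally bounded in $L^\infty_tL^2_x$ and $E\in L^1_\loc$.

Linear functions $S$ in \eqref{adm} give $y_t=\dive F$. The usual chain rule now applies, and comparing it with \eqref{adm} gives $F\cdot\nabla y\ge c_0E$ a.e. Put $Y=|\nabla y|^{p-2}\nabla y$. Then $F=BY$ for the bounded, uniformly positive definite matrix field
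$$
B=|Y|^{-2}\big((F\cdot Y)\,\mathrm{Id}+F\otimes Y-Y\otimes F\big),
$$
with $B=\mathrm{Id}$ where $Y=0$. By the result recalled above, all limits $y$ obtained in this way have a common modulus of continuity in $P_{1/2}$.

Fix $\theta$, of the required form, so small that each of these limits differs from $y(0,0)$ by at most $\frac14$ on $(-\theta^\lambda,\theta^\lambda)\times B_\theta(0)$. This set contains both cylinders in the statement, because $\lambda\le p$. If no $\delta_0$ worked for this $\theta$, a sequence of counterexamples would contradict the convergence in $L^q_\loc$.
\end{proof}

\subsection{Uniqueness}

\begin{proof}[Proof of Theorem \ref{thm}(b)]
We divide the argument into eight steps.

\step{Step 1. The defect measure.}
By \eqref{enw} and \eqref{pt}, $\tau=0$ a.e.\ on $\{w=0\}$. Since $w_t=\dive\tau$, we can define
\begin{equation}\label{pi}
\pi:=(w^+)_t-\dive(\chi_{\{w>0\}}\tau)=(w^-)_t+\dive(\chi_{\{w<0\}}\tau).
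\end{equation}
Convex approximations of $s^+$ in \eqref{convw} give $\pi\le2|\mu_s|$. So $\pi$ is a locally finite measure in $Q$. In Steps 1--7 we prove that
\begin{equation}\label{kato}
\pi\le0 .
\end{equation}

Suppose not. By the Hahn and Radon--Nikodym theorems and inner regularity, there are a compact set $K\subset Q$ and $h_0\in(0,1)$ such that
$$
\capp(K)=0,\qquad |\mu|(K)>0,\qquad \pi\rest K\ge h_0|\mu|\rest K,
$$
and such that $\mu\rest K$ has constant sign. Fix an open set $D$ with $K\subset D\Subset Q$, and consider the finite measure on $D$
$$
m_0=(|\pi|+|\mu|)\rest(D\setminus K)+\big(|\nabla T_2(u)|^p+|\nabla T_2(v)|^p\big)\,dx\,dt .
$$
Then $m_0(K)=0$. Moreover, in $D$ and for one choice of the sign,
\begin{equation}\label{m0}
\pi\ge h_0|\mu|-m_0,\qquad |\mu_d|\le m_0,\qquad \pm\mu\ge|\mu|-2m_0 .
\end{equation}

\step{Step 2. A chain of intrinsic cylinders.}
For $z=(t_z,x_z)\in K$ and $r,\ell>0$ let
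$$
Q(z;r,\ell)=(t_z-s,t_z+s)\times B_r(x_z),\qquad s=\ell^{2-p}r^p,\qquad M=\ell r^N .
$$
The map $(t,x)\mapsto(t_z+st,x_z+rx)$ sends $P_1$ onto this cylinder. We pull functions and measures back to $P_1$ and mark them with a hat, after the following normalization. The functions $u,v,w$ are divided by $\ell$; $G$ is multiplied by $r/\ell$; $\sigma,\tau$ are multiplied by $(r/\ell)^{p-1}$; $e$ is multiplied by $(r/\ell)^p$; masses of measures are divided by $M$. Relations \eqref{convu}, \eqref{renu}, \eqref{convw}, \eqref{pt} and \eqref{pi} keep their form, and on corresponding sets
\begin{equation}\label{scal}
\int\hat e=\frac1{\ell M}\int e .
\end{equation}

We say that the cylinder is \emph{controlled} if it lies in $D$ and
$$
\osc(u;Q(z;r,\ell))\le\ell,\qquad \osc(v;Q(z;r,\ell))\le\ell,\qquad |\mu|(Q(z;r,\ell))\le\delta_0M .
$$
In this case $(\hat u,\hat\sigma,|\hat\mu|)$ and the corresponding triple for $v$ are admissible, by \eqref{convu}.

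Fix a small $s_0>0$. Let $\ell_0$ be a large power of $2$, and define $r_0$ by $\ell_0^{2-p}r_0^p=s_0$. Then $\ell_0r_0^N=s_0^{N/p}\ell_0^{\lambda/p}\to\infty$ as $\ell_0\to\infty$. Since $u,v\in L^q(D)$ by Lemma \ref{marc}, we can fix $\ell_0$ so that $Q(z;r_0,\ell_0)$ is controlled for all $z\in K$.

Set $r_j=\theta^jr_0$ and $c_1=\delta_0\theta^N/2$. We define heights $\ell_j=\ell_j(z)$ recursively, starting from $\ell_0$, and we write $Q_j(z)=Q(z;r_j,\ell_j)$, $s_j=\ell_j^{2-p}r_j^p$, $M_j=\ell_jr_j^N$. Call the index $j$ \emph{active} for $z$ if
\begin{equation}\label{active}
|\mu|\big(Q(z;r_{j+1},\ell_j/2)\big)>c_1M_j ,
\end{equation}
and put
$$
\ell_{j+1}=\begin{cases}\theta^{-N}\ell_j&\text{if $j$ is active},\\ \ell_j/2&\text{otherwise}.\end{cases}
$$
The heights are Borel functions of $z$ with values in $\{2^i:i\in\mathbb Z\}$. With $c_2=2^{p-2}\theta^p$, the ratio $s_{j+1}/s_j$ equals $\theta^\lambda$ or $c_2$. So the cylinders are nested, they shrink uniformly, and
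\begin{equation}\label{ratios}
c_2s_j\le s_{j+1}\le\tfrac14s_j,\qquad M_{j+1}\ge\tfrac12\theta^NM_j,\qquad M_j^{2-p}=s_jr_j^{-\lambda}.
\end{equation}

By induction, every $Q_j(z)$ is controlled. Indeed, Lemma \ref{decay}(ii) bounds the oscillations on $Q_{j+1}(z)$ by $\ell_j/2\le\ell_{j+1}$. If $j$ is active, the bound on the measure holds because $M_{j+1}=M_j$. Otherwise it is the negation of \eqref{active}.

For the functions rescaled from any $Q_j(z)$ we have, uniformly in $z$ and $j$,
\begin{equation}\label{unif}
\int_{P_{3/4}}\hat G^{q_1}\le C,\qquad \int_{P_{1/2}\cap\{|\hat w|<h\}}\hat e\le Ch\quad\text{for all }h>0 .
\end{equation}
The first bound is Lemma \ref{decay}(i). It makes $\hat\sigma$, $\hat\tau$ and $\hat G^{2-p}$ equi-integrable on $P_{3/4}$. The second follows from \eqref{convw} with $\Phi=\Theta_h$, since $\osc(\Theta_h(\hat w);P_1)\le2$ and constants do not contribute to the time derivative.

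\step{Step 3. A covering property.}
We claim that there are $J\ge1$ and $C$ such that, for every finite measure $m\ge0$ on $D$ and every $\Lambda>0$,
\begin{equation}\label{weak}
|\mu|\big(\{z\in K:\ m(Q_j(z))\ge\Lambda M_j(z)\text{ for some active }j>J\}\big)\le\frac{C\,m(D)}\Lambda .
\end{equation}

Choose $J$ with $\theta^{-\lambda J}\ge4c_1^{p-2}/c_2$. Suppose that $j'\ge j>J$, that $j'$ is active for $z'$, and that $Q_{j'}(z')$ meets $Q_j(z)$. We show that $z'\in Q_{j-J}(z)$. Write $s'=s_{j'}(z')\le s_0/4$, and let $i$ be the largest index in $\{0,\dots,j-1\}$ with $s_i(z)\ge4s'$. Since $s_j(z)+2s'\le s_i(z)$ and $r_j+2r_{j'}\le r_i$, we have $Q_{j'}(z')\subset Q_i(z)$. If $i=j-1$ we are done. Otherwise $s_i(z)\le4s'/c_2$. The inclusion and \eqref{active} give $c_1M_{j'}(z')\le M_i(z)$. Raising this to the power $2-p$ and using \eqref{ratios}, we find
$$
c_1^{2-p}s'r_{j'}^{-\lambda}\le s_i(z)r_i^{-\lambda}\le\frac{4s'}{c_2}r_i^{-\lambda}.
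$$
Hence $j-i\le j'-i\le J$, and $z'\in Q_i(z)\subset Q_{j-J}(z)$.

Now consider all the cylinders $Q_j(z)$ which occur in \eqref{weak}. For $j=J+1,J+2,\dots$ in turn, select a maximal family of those of index $j$ which are disjoint from each other and from the ones already selected. By what we just proved, the set in \eqref{weak} is covered by the cylinders $Q_{j-J}(z)$ corresponding to the selected ones. Moreover
$$
|\mu|(Q_{j-J}(z))\le M_{j-J}(z)\le CM_j(z)\le\frac C\Lambda\,m(Q_j(z)).
$$
Summing gives \eqref{weak}.

If $m(K)=0$, we can apply \eqref{weak} to the restrictions of $m$ to smaller and smaller neighbourhoods of $K$. We obtain, for $|\mu|$-a.e.\ $z\in K$,
\begin{equation}\label{diff}
\frac{m(Q_j(z))}{M_j(z)}\to0\quad\text{as $j\to\infty$ along active indices}.
\end{equation}

\step{Step 4. The difference changes sign at active scales.}
We claim that there is $\gamma\in(0,1)$ with the following property. If $j$ is active for $z$ and $m_0(Q_j(z))\le\gamma M_j(z)$, then
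\begin{equation}\label{sign}
\int_{P_{1/2}}|\nabla g|\ge\gamma
\end{equation}
for every $g\in L^1(-\frac12,\frac12;W^{1,1}(B_{1/2}))$ with $g=1$ on $\{\hat w>\gamma\}$ and $g=0$ on $\{\hat w<0\}$.

Suppose that this fails for $\gamma=1/n$, for each $n\geq2$, and call $\hat w_n,\hat\tau_n,\hat\pi_n,g_n$ the corresponding objects. Fix $\phi(t,x)=\zeta(t)\xi(x)\in C_c^\infty(P_{1/2})$, with $0\le\zeta,\xi\le1$ and $\phi=1$ on $P_{1/4}$. The cylinder in \eqref{active} corresponds to a subset of $P_{1/4}$, so \eqref{m0} gives
\begin{equation}\label{pos}
\langle\hat\pi_n,\phi\rangle\ge h_0c_1-1/n .
\end{equation}
By Lemma \ref{decay}(i), along a subsequence, there are constants $b_n$ such that $\hat w_n-b_n$ converges a.e.\ and in $L^1(P_{1/2})$, and $\hat\tau_n\rightharpoonup\tau_*$ in $L^1(P_{1/2})$.

If $b_n\to-\infty$ along a subsequence, then $\hat w_n^+$ and $\chi_{\{\hat w_n>0\}}\hat\tau_n$ tend to zero in $L^1(P_{1/2})$. By the first formula in \eqref{pi}, this contradicts \eqref{pos}. The second formula excludes $b_n\to+\infty$. So we may assume that $\hat w_n\to w_*$ a.e.\ and in $L^1(P_{1/2})$, and then $(w_*)_t=\dive\tau_*$.

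By \eqref{pt} and \eqref{unif}, the integral of $|\hat\tau_n|$ over $P_{1/2}\cap\{|\hat w_n|<h\}$ is at most $Ch^{1/p'}$. Hence $\hat\tau_n\to0$ in $L^1(\{w_*=0\})$. It follows that $\tau_*=0$ a.e.\ on $\{w_*=0\}$, and that $\chi_{\{\hat w_n>0\}}\hat\tau_n\rightharpoonup\chi_{\{w_*>0\}}\tau_*$.

Along a further subsequence, $\|\nabla g_n(t)\|_{L^1(B_{1/2})}\to0$ for a.e.\ $t$. By Poincar\'e's inequality, for a.e.\ $t$ one of the sets $\{w_*(t)>0\}$ and $\{w_*(t)<0\}$ is then negligible. Consider the absolutely continuous function $f(t)=\int w_*(t)\xi\,dx$, whose derivative is $f'=-\int\tau_*\cdot\nabla\xi\,dx$. Since $w_*(t)$ has one sign, $\tau_*=0$ on $\{w_*=0\}$, and $\nabla\xi=0$ on $\{\xi=0\}$, we have for a.e.\ $t$
$$
\int w_*^+\xi\,dx=f^+,\qquad \int\chi_{\{w_*>0\}}\tau_*\cdot\nabla\xi\,dx=-\chi_{\{f>0\}}f'=-(f^+)' .
$$
Therefore $\langle\hat\pi_n,\phi\rangle\to-\int(f^+\zeta)'\,dt=0$. This contradicts \eqref{pos} and proves the claim.

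\step{Step 5. The sum of the heights diverges.}
We show that
\begin{equation}\label{wolff}
\sum_j\ell_j(z)=\infty\qquad\text{for $|\mu|$-a.e. }z\in K .
\end{equation}

Define $\eps_0\in(0,1)$ by $\theta^{\eps_0}=\frac12$, and use the notation of Lemma \ref{frost}. If $z$ has only finitely many active indices, then for large $j$ the numbers $\ell_j$, $s_j$, $M_j$ are constant multiples of $r_j^{\eps_0}$, $r_j^\kappa$, $r_j^{N+\eps_0}$. So $z$ belongs to one of the compact sets
$$
K_n=\{z\in K:\ |\mu|(R_r(z))\le nr^{N+\eps_0}\text{ for all }r>0\}.
$$
A cylinder $R_r(z')$ that contains a point $z\in K_n$ lies in $R_{2r}(z)$. Hence $|\mu|\rest K_n$ is diffuse by Lemma \ref{frost}, and it vanishes because $\capp(K)=0$.

Thus $|\mu|$-a.e.\ $z\in K$ has infinitely many active indices. Since the $\nu^k$ are diffuse, we may also assume that $z$ satisfies \eqref{diff} for $m=m_0+|\nu^k|$ and all integers $k$. Suppose that $\sum_j\ell_j<\infty$ at such a point. Let $b_j$ be the constant which attains $\osc(u;Q_j(z))$. By \eqref{ratios}, $|b_{j+1}-b_j|\le C\ell_j$, so there is an integer $k\ge1+\sup_j|b_j|$. We rescale from $Q_j(z)$ the identity
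$$
(u-T_k(u))_t-\dive(\chi_{\{|u|>k\}}\sigma)=\mu-\mu_d-\nu^k
$$
and test it with the function $\phi$ of Step 4.

The set $\{|u|>k\}$ corresponds to a subset of $\{|\hat u-b_j/\ell_j|>1/\ell_j\}$, whose measure tends to zero. The rescaled function $|u-T_k(u)|/\ell_j$ is at most $|\hat u-b_j/\ell_j|$, which is bounded in $L^q(P_1)$, and $\hat\sigma$ is equi-integrable. So the left-hand side tends to zero. For active $j$, by \eqref{m0}, the absolute value of the right-hand side is at least
$$
c_1-\frac{(3m_0+|\nu^k|)(Q_j(z))}{M_j(z)},
$$
which tends to $c_1$. This contradiction proves \eqref{wolff}.

\step{Step 6. The heights are unbounded.}
Let $(z,j)$ be as in Step 4. The choice $g=\min\{\hat w^+/\gamma,1\}$ in \eqref{sign} gives
$$
\int_{P_{1/2}\cap\{|\hat w|<1\}}|\nabla\hat w|\ge\gamma^2 .
$$
The points where $|\nabla\hat w|<1/R$ contribute at most $C/R$ to this integral. By \eqref{pt} and \eqref{unif}, those where $|\nabla\hat w|>R$ contribute at most
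$$
C\Big(\int_{P_{1/2}\cap\{\hat G>R\}}\hat G^{2-p}\Big)^{1/2}\le CR^{(2-p-q_1)/2}.
$$
Fix $R$, independent of $z$ and $j$, so that the remaining points contribute at least $\gamma^2/2$. By \eqref{pt}, \eqref{unif} and the Cauchy--Schwarz inequality, the integral of $\hat e$ over them is at least a fixed $c>0$. In view of \eqref{scal}, with $\ell=\ell_j(z)$ we get
$$
\int_{Q_j(z)\cap A_{j,\ell}}e\ge c\,\ell M_j(z),\qquad
A_{j,\ell}=D\cap\{|w|<\ell\}\cap\Big\{\frac1R\le\frac{r_j|\nabla w|}\ell\le R\Big\}.
$$

Let $K_{j,\ell}$ be the set of $z\in K$ such that $j$ is active, $\ell_j(z)=\ell$ and $m_0(Q_j(z))\le\gamma M_j(z)$. For fixed $\ell$, the sets $A_{j,\ell}$ have overlap bounded in terms of $R$ and $\theta$. Using \eqref{weak} for each $j$, and then \eqref{enw}, we obtain
$$
\sum_{j>J}\ell\,|\mu|(K_{j,\ell})\le C\sum_{j>J}\int_{A_{j,\ell}}e\le C\ell .
$$
Sum this over all dyadic $\ell\le L$, with $L$ an arbitrary integer, and recall \eqref{diff} for $m_0$. It follows that the sum of $\ell_j(z)$ over the active indices is finite at $|\mu|$-a.e.\ point of $K$ where the heights are bounded. By construction,
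$$
\sum_j\ell_j\le2\ell_0+2\theta^{-N}\sum_{j\text{ active}}\ell_j .
$$
Comparing with \eqref{wolff}, we conclude that $\sup_j\ell_j(z)=\infty$ for $|\mu|$-a.e.\ $z\in K$.

\step{Step 7. Large heights are impossible.}
Fix $0<\delta<\gamma/2$ and $0<\eps<\theta^N\delta^2$. In this step the constants do not depend on $\delta$, $\eps$ or $k$. Let $m_k$ be the measure with density $k\,e/w^2$ on the set
$$
D\cap\{\theta^N\eps^2k<w<\eps k\}\cap\{\max(|u|,|v|)>\theta^N\delta^2k\}.
$$
We cover this set by at most $C|\log\eps|$ strips $\{\ell/2\le w<\ell\}$, with $\ell=2^{-i}\eps k>\theta^N\eps^2k$. By Lemma \ref{quad}, each strip has mass at most $C\eps^{-2}\omega(\theta^N\delta^2k)+C\delta^{-2}$. So, for $k$ large,
\begin{equation}\label{mk}
m_k(D)\le C\delta^{-2}|\log\eps| .
\end{equation}

For $k>\ell_0$ let $j=j(z,k)$ be the first index with $\ell_{j+1}(z)>k$. By Step 6 it exists for $|\mu|$-a.e.\ $z\in K$. It is active, it satisfies $\theta^Nk<\ell_j\le k$, and it tends to infinity with $k$, uniformly in $z$. By \eqref{weak} and \eqref{mk}, if $C_1$ is large enough, the points where $m_k(Q_j(z))\ge C_1\delta^{-2}|\log\eps|M_j(z)$ have $|\mu|$-measure at most $|\mu|(K)/2$. By \eqref{diff}, the measure of the points where $m_0(Q_j(z))>\delta^2M_j(z)$ tends to zero as $k\to\infty$.

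We can therefore choose $k$ with $\theta^N\delta^2k\ge1$ and a point $z$ outside these two sets. After rescaling from $Q_j(z)$, and by \eqref{scal}, we have $\hat m_0(P_1)\le\delta^2\le\gamma$ and
\begin{equation}\label{logw}
\int_A\frac{\hat e}{\hat w^2}\le C_1\delta^{-2}|\log\eps|,
\end{equation}
where $A=P_{1/2}\cap\{\eps^2<\hat w<\eps\}\cap\{\max(|\hat u|,|\hat v|)>\delta^2\}$.

We also need an estimate where $\hat u$ is small. Let $\delta^2\le h\le1$, so that $1/\ell_j\le h$. We use \eqref{renu} for $\hat u$ with $S=\Phi_{1/\ell_j,h}$, and we test it with $\psi^p$, where $\psi\in C_c^\infty(P_1)$, $0\le\psi\le1$ and $\psi=1$ on $P_{1/2}$. The definition of $m_0$ gives
$$
|\hat\mu_d|(P_1)+\ell_j\int_{P_1}H'(\ell_j\hat u)\,\hat\sigma\cdot\nabla\hat u\le C\hat m_0(P_1)\le C\delta^2 .
$$
Hence, by \eqref{Phi},
$$
\frac\alpha h\int H'(\hat u/h)|\nabla\hat u|^p\psi^p\le C\delta^2+Ch+C\int H'(\hat u/h)|\nabla\hat u|^{p-1}\psi^{p-1}.
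$$
Since $\delta^2\le h\le h^{p-1}$, Young's inequality yields $\int_{P_{1/2}\cap\{|\hat u|<h\}}|\nabla\hat u|^p\le Ch^p$. Summing over dyadic strips, we get
\begin{equation}\label{logu}
\int_{P_{1/2}\cap\{\delta^2<|\hat u|<\delta\}}\frac{|\nabla\hat u|^p}{|\hat u|^p}\le C|\log\delta| .
\end{equation}
The same estimate holds for $\hat v$.

Let $X_\delta(s)$ be equal to $0$ for $s\le\delta^2$, to $\log(s/\delta^2)/|\log\delta|$ for $\delta^2<s<\delta$, and to $1$ for $s\ge\delta$. Define $X_\eps$ in the same way, and put
$$
g=X_\eps(\hat w)\max\{X_\delta(|\hat u|),X_\delta(|\hat v|)\}.
$$
Then $g=0$ on $\{\hat w<0\}$. On $\{\hat w>\gamma\}$ we have $\max(|\hat u|,|\hat v|)>\gamma/2>\delta$, so $g=1$ there. We apply \eqref{sign} and estimate $\nabla g$ by H\"older's inequality, using \eqref{pt}, \eqref{unif}, \eqref{logw} and \eqref{logu}:
\begin{align*}
\gamma\le\int_{P_{1/2}}|\nabla g|
&\le\frac C{|\log\eps|}\Big(\int_A\frac{\hat e}{\hat w^2}\Big)^{1/2}\Big(\int_{P_{1/2}}\hat G^{2-p}\Big)^{1/2}+\frac{C|\log\delta|^{1/p}}{|\log\delta|}\\
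&\le\frac C{\delta\,|\log\eps|^{1/2}}+\frac C{|\log\delta|^{1/p'}} .
\end{align*}
This is false if we choose first $\delta$ and then $\eps$ small enough. So \eqref{kato} holds.

\step{Step 8. Conclusion.}
The solutions $u$ and $v$ have the same initial datum. Hence \eqref{wn} holds in $(-1,T)\times\Omega$ once all its terms are extended by zero for $t\le0$. Let $\zeta\in C_c^\infty(-1,T)$ be nonincreasing on $[0,T)$ and let $\phi\in C_c^\infty(Q)$, both with values in $[0,1]$. We apply Lemma \ref{chain}(ii) to $w_n$ on the larger cylinder, with $\psi=\zeta(1-\phi)$ and with a convex approximation $\Phi$ of $s^+$ which vanishes for $s\le0$. We drop the term containing $\Phi''$, let $n\to\infty$, and then let $\Phi$ tend to $s^+$. Since $\nabla\psi$ has compact support in $Q$, by \eqref{lim} we get
$$
-\int_Qw^+\zeta'-\langle\pi,\zeta\phi\rangle\le2\int_Q(1-\phi)\,d|\mu_s| .
$$
Using \eqref{kato} and letting $\phi\uparrow1$, we find $\int_Qw^+|\zeta'|=0$. Thus $u\le v$, and $u=v$ by symmetry.

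By uniqueness, the solutions $u$ and $\bar u$ in the statement are the limits of the approximations $u_n,\bar u_n$ of part (a). Test the difference of their equations with $T_k((u_n-\bar u_n)^+)/k$. This gives \eqref{contr} for $u_n,\bar u_n$ and, as $k\to0$, the bound $\|(u_n-\bar u_n)^+(t)\|_{L^1(\Omega)}\le d$. Both estimates pass to the limit by Fatou's lemma.
\end{proof}

\section{Further consequences and remarks}\label{further}

\subsection{The stationary problem}
Let $a=a(x,\xi)$, and let $\mu=\mu_d+\mu_s$ be a bounded measure on $\Omega$, decomposed with respect to the elliptic $p$-capacity. It is proved in \cite{DMOP} that the problem
\begin{equation}\label{ell}
-\dive a(x,\nabla u)=\mu\ \text{ in }\Omega,\qquad u=0\ \text{ on }\partial\Omega,
\end{equation}
has a renormalized solution, and that every such solution $u$ has the following properties. It is finite quasi-everywhere, $T_k(u)\in W^{1,p}_0(\Omega)$, and $|u|^{p-1}\in L^s(\Omega)$ for $s<\frac N{N-p}$. Moreover
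\begin{equation}\label{ellk}
-\dive a(x,\nabla T_k(u))=\mu_d\rest\{|u|<k\}+\lambda_k^+-\lambda_k^-,
\end{equation}
where the nonnegative measures $\lambda_k^\pm$ converge tightly to $\mu_s^\pm$.

\begin{corollary}
Let $\frac{2N}{N+1}<p\le2$ and assume \eqref{a1}--\eqref{a5}. For every bounded measure $\mu$, the renormalized solution of \eqref{ell} is unique.
\end{corollary}

\begin{proof}
Let $u,v$ be two solutions. They belong to $L^1(\Omega)$, because $N(p-1)>N-p$. Since $\mu_d\in L^1(\Omega)+W^{-1,p'}(\Omega)$ (see \cite{BGO}), the measure $dt\otimes\mu_d$ is diffuse. Time-independent functions in the definition of $\capp$ show that $dt\otimes\mu_s$ is concentrated on a set of zero capacity. By \eqref{ellk} and \eqref{crit}, for every $T$ the functions $u$ and $v$ are renormalized solutions of \eqref{pb}, with data $(dt\otimes\mu,u)$ and $(dt\otimes\mu,v)$. We apply \eqref{contr} in both orders, and \eqref{enw}, whose proof does not involve the initial data, on the set $\{u=v\}$. This gives
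$$
T\int_{\Omega\cap\{|u-v|<k\}}[a(x,\nabla u)-a(x,\nabla v)]\cdot(\nabla u-\nabla v)\le k\|u-v\|_{L^1(\Omega)} .
$$
Letting $T\to\infty$ we get $\nabla u=\nabla v$ a.e. Consequently
$$
|\nabla T_1(T_n(u)-T_n(v))|\le|\nabla u|\chi_{\{n-1<|u|<n\}}+|\nabla v|\chi_{\{n-1<|v|<n\}} .
$$
The right-hand side is bounded in $L^p(\Omega)$, as one sees by testing \eqref{ellk} for $k=n$ with $T_n(u)-T_{n-1}(u)$, and likewise for $v$. It therefore tends to zero in $L^1(\Omega)$, and Poincar\'e's inequality gives $T_1(u-v)=0$.
\end{proof}

\subsection{Optimality of the lower bound on $p$}
Very fast diffusion does not spread a point mass; for initial data this is well known (see \cite{BF,DH}). The same obstruction appears in our setting.

\begin{proposition}\label{nonex}
Let $1<p\le\frac{2N}{N+1}$ and assume \eqref{a1}--\eqref{a3}. If $\mu$ is the Dirac mass at a point $(t_0,x_0)\in Q$, then \eqref{pb} has no renormalized solution.
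\end{proposition}

\begin{proof}
Let $u$ be a solution. We work in $I\times\Omega$, where $t_0\in I\Subset(0,T)$. By Proposition \ref{basic}(i), a test function of the form $\zeta(t)\xi((x-x_0)/r)$ gives
\begin{equation}\label{one}
1\le C\int_{I\times B_r(x_0)}|u|+\frac Cr\int_{I\times B_r(x_0)}|\sigma| .
\end{equation}
From $u\in L^1(Q)$ and \eqref{enu} we have $|\{|\nabla u|>\Lambda\}|\le Ck\Lambda^{-p}+o(1/k)$. Taking $k=\eps\Lambda^{p/2}$ with $\eps$ arbitrary, we see that this measure is $o(\Lambda^{-p/2})$ as $\Lambda\to\infty$. So $|\{|\sigma|>\Lambda\}|=o(\Lambda^{-p'/2})$, and $p'/2\ge\frac N{N-1}$. Hence
$$
\int_{I\times B_r(x_0)}|\sigma|\le Cr^N\Lambda+o\big(\Lambda^{-1/(N-1)}\big).
$$
The choice $\Lambda=\eps r^{1-N}$, with $\eps$ arbitrary, shows that this integral is $o(r)$. As $r\to0$ we contradict \eqref{one}.
\end{proof}

Theorem 1 of \cite{PP} is stated for all $p>1$. By Remark \ref{rem} and Proposition \ref{nonex}, it needs the assumption $p>\frac{2N}{N+1}$. In its proof, this assumption enters through the strong convergence of the approximate solutions in $L^1(Q)$.

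\subsection{Strict monotonicity does not imply uniqueness}
For diffuse data, uniqueness holds under \eqref{a1}--\eqref{a3} alone. This is no longer so for singular data. A related phenomenon, for $p$-harmonic Green functions in metric spaces, was found in \cite{BBEZ}.

\begin{proposition}
Let $p=2$, $\Omega=B_1(0)$ and $u_0=0$. There are a function $a$ satisfying \eqref{a1}--\eqref{a3} with $b=0$, and a Dirac mass $\mu$, for which \eqref{pb} has two different nonnegative renormalized solutions. For both of them $\nu^k\ge0$.
\end{proposition}

\begin{proof}
We shift time so that the mass is at $(0,0)$ and the time interval is $(t_1-T,t_1)$, with $t_1>0$ small. All the functions defined below are zero for $t<0$. Let $u$ be the Dirichlet heat kernel of $\Omega$ with pole at the origin. Near the pole it differs from the Gaussian kernel by a smooth function. So, if $t_1$ is small,
\begin{equation}\label{heat}
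u\ge ct^{-N/2},\qquad |\nabla u|\ge ct^{-(N+1)/2}\qquad\text{for }\sqrt t\le|x|\le3\sqrt t .
\end{equation}

For $|y_0|=2$ and $y=y_0+\eta$ with $|\eta|<1$, set
\begin{gather*}
U_{y_0}(y)=(1-|\eta|^2)^2,\\
Z_{y_0}(y)=-\frac12(1-|\eta|^2)^2\eta-\frac{2(1-|\eta|^2)}{N-1}\big(|\eta|^2y_0-(y_0\cdot\eta)\eta\big),
\end{gather*}
and extend both functions by zero. A direct computation gives
$$
\dive Z_{y_0}=-\tfrac12\dive(yU_{y_0}),\qquad Z_{y_0}\cdot\nabla U_{y_0}=2|\eta|^2(1-|\eta|^2)^3\ \text{ for }|\eta|<1 .
$$
Let $U=U_{y_0}-U_{-y_0}$, $Z=Z_{y_0}-Z_{-y_0}$ and
$$
w=\eps t^{-N/2}U(x/\sqrt t),\qquad \tau=\eps t^{-(N+1)/2}Z(x/\sqrt t).
$$
Then $w_t=\dive\tau$ for $t>0$, and also across $t=0$ because $\int U=0$. At a.e.\ point, either $\tau\cdot\nabla w>0$ or $\tau=\nabla w=0$. By \eqref{heat}, for $\eps$ small we have $|w|\le u/2$ and $|\tau|+|\nabla w|\le|\nabla u|/4$. Put $v=u+w$.

We construct $a$ through Minty's parametrization of monotone graphs \cite{Mi}. Where $\tau\cdot\nabla w>0$, define for $\zeta\in\R^N$
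$$
F(\zeta)=\frac{\nabla w-\tau}{|\nabla w+\tau|}\Big(|\nabla w+\tau|-|\zeta-2\nabla u-\nabla w-\tau|\Big)^+ ,
$$
and elsewhere let $F=0$. For fixed $(t,x)$, the map $F$ has Lipschitz constant less than one, and $|F(\zeta)|\le|\zeta|/6$. By the contraction principle, the formula
$$
a\Big(t,x,\frac{\zeta+F(\zeta)}2\Big)=\frac{\zeta-F(\zeta)}2
$$
defines a Carath\'eodory function. The bound on $|F|$ gives \eqref{a1} and \eqref{a2}. If $\xi,\xi'$ correspond to $\zeta\ne\zeta'$, then
$$
4[a(t,x,\xi)-a(t,x,\xi')]\cdot(\xi-\xi')=|\zeta-\zeta'|^2-|F(\zeta)-F(\zeta')|^2>0,
$$
which is \eqref{a3}. The choices $\zeta=2\nabla u$ and $\zeta=2\nabla u+\nabla w+\tau$ give
$$
a(t,x,\nabla u)=\nabla u,\qquad a(t,x,\nabla v)=\nabla u+\tau .
$$
So $u$ and $v$ both solve the equation with the Dirac mass in the sense of distributions.

We check Definition \ref{def} for $v$; the argument for $u$ is the same. For positive times $v$ is an energy solution of the homogeneous equation, with bounded mass. Hence $\int|\nabla T_k(v)|^2\le Ck$, and $T_k(v)$ is a supersolution for $t>0$. It is nonnegative and vanishes for $t<0$, so it is a supersolution in the whole cylinder. Thus $\nu^k=T_k(v)_t-\dive a(t,x,\nabla T_k(v))$ is a nonnegative measure, and it is finite. Since $v\le2u$, its support shrinks to the pole as $k\to\infty$. So its distributional convergence to the Dirac mass is tight. Finally, points have zero capacity (see \cite[Theorem 2.15]{DPP}), so $\mu=\mu_s$.
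\end{proof}

\begin{remark}
The assumption $p\le2$ is essential to Step 7, where the first inequality in \eqref{pt} turns a bound on $e$ into a bound on $\nabla w$. For $p>2$ the factor $G^{2-p}$ blows up at the common critical points of the two solutions. We do not know whether Theorem \ref{thm}(b) holds in that range.
\end{remark}

\end{document}
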